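\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\cV}{\mathcal V}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}\newcommand{\eps}{\varepsilon}
\newcommand{\fc}{\mathfrak c}\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}\newcommand{\fu}{\mathfrak u}
\newcommand{\tO}{\widetilde\Omega}\newcommand{\tB}{\widetilde B}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Poi}{Poi}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Small values of random quadratic forms]{Poisson statistics for small values of random indefinite quadratic forms}
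\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the values of a random indefinite quadratic form in $n\ge3$ variables at primitive integer vectors of length at most $T$. We prove that at the critical scale $T^{2-n}$ they converge to a Poisson process. In particular, the smallest value in Oppenheim's problem has an exponential limit law in every fixed dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a nondegenerate indefinite real quadratic form in $n\ge3$ variables, and put
\[
m_T(Q):=\min\big\{|Q(x)|:\ x\in\Z^n,\ 0<\|x\|\le T\big\}.
\]
Margulis' solution \cite{Mar} of the Oppenheim conjecture shows that $m_T(Q)\to0$ unless $Q$ is proportional to a rational form. For almost every $Q$ one has $m_T(Q)=T^{2-n+o(1)}$; see \cite{GGN,GK,AM}. Our purpose is to find the distribution of $m_T$ at this scale. We set
\[
c_Q:=\lim_{\eps\to0}\frac{\vol\{x\in\R^n:\ \|x\|\le1,\ 0<Q(x)<\eps\}}{2\zeta(n)\,\eps},
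\]
and fix an absolutely continuous probability measure $\mathbb P$ on the set of indefinite forms in $n$ variables.

\begin{thm}\label{th:min}
Let $n\ge3$. For every $\tau>0$,
\[
\mathbb P\big(c_Q\,T^{n-2}\,m_T(Q)>\tau\big)\longrightarrow e^{-2\tau}\qquad\text{as }T\to\infty .
\]
\end{thm}

We obtain this from a description of all the small values. For $I\subset\R$ let
\[
\mathcal N_T(Q,I):=\#\big\{\pm x\in\Z^n\text{ primitive}:\ \|x\|\le T,\ c_Q\,T^{n-2}Q(x)\in I\big\}.
\]

\begin{thm}\label{th:poisson}
Let $n\ge3$, and let $I_1,\dots,I_k$ be disjoint bounded intervals. As $T\to\infty$, the variables $\mathcal N_T(\cdot,I_i)$ converge jointly in distribution, with respect to $\mathbb P$, to independent variables with laws $\Poi(|I_i|)$.
\end{thm}

The minimum $m_T(Q)$ is attained at a primitive vector, so Theorem \ref{th:min} follows by taking $I_1=[-\tau,\tau]$.

Values in a fixed interval were counted by Eskin, Margulis and Mozes \cite{EMM}. Bourgain \cite{Bou} studied small values of generic diagonal ternary forms. The exponent $2-n$ above is due to Ghosh, Gorodnik and Nevo \cite{GGN} and Ghosh and Kelmer \cite{GK} for $n=3$, and to Athreya and Margulis \cite{AM} in general. Kelmer and Yu \cite{KY} proved asymptotic formulas for intervals of length $T^{-\kappa}$ with $\kappa<n-2$. At the critical scale, the second moment formula of Rogers \cite{Rog} gives tightness but no limit law. Poisson laws for random lattices were proved by S\"odergren \cite{Sod} when the dimension tends to infinity, and by Bj\"orklund and Gorodnik \cite{BG}, together with Weibull laws for minima, along sparse families of scales. Here the dimension is fixed and there is a single scale. This is also the situation of the Berry--Tabor conjecture, where the results of \cite{Van,KMW} concern correlations of bounded order.

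We use no moment formula for lattices beyond the second. Each solution defines a thin slab in the space of forms, so a limiting process is a stationary process of hyperplanes. Such processes go back to Davidson, and Kallenberg showed that they need not be Poisson; see \cite{Kal1,Kal2}. Assuming that our limit is not Poisson, we construct a factor whose self-joinings near the diagonal form a Lie group. A $p$-adic spectral gap restricts the action of this group. We then follow two nearby configurations over growing boxes, in the spirit of Ratner \cite{Rat}, and find that the factor has fewer configurations than stationarity requires. The argument gives no rate of convergence.

\subsection*{Organisation of the paper}
After fixing notation in Section \ref{sec:not}, we construct the limiting process in Section \ref{sec:lim} and study its linear statistics in Section \ref{sec:flat}. Section \ref{sec:gap} produces the factor, and Section \ref{sec:lie} describes its symmetries. Section \ref{sec:box} compares configurations on large boxes. The theorems are proved in Section \ref{sec:proof}.

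\section{Notation}\label{sec:not}

Fix an indefinite diagonal form $Q_0$ with coefficients $\pm1$. We write
\[
H:=\SO(Q_0)^\circ,\qquad \cV:=\{v\ne0:\ Q_0(v)=0\}/\pm,\qquad \Theta:=\cV/\R_{>0}.
\]
Let $dv$ be the $H$-invariant measure on $\cV$ obtained by disintegrating Lebesgue measure on $\R^n/\pm$ along $Q_0$. To $\pm y\in\R^n$ we attach the coordinates
\[
(s,v):=\big(T^{n-2}Q_0(y),\ \pm y/T\big).
\]
For a lattice $\Lambda$, let $\Xi_T(\Lambda)$ be the set of coordinates of its primitive vectors.

Let $G$ be the additive group of quadratic forms modulo $\R Q_0$, viewed as functions on $\cV$. Thus $\dim G\ge5$. We put $x_0(v):=\|v\|^2$, and $x(\theta):=x(v)/\|v\|^2$ when $v$ lies over $\theta\in\Theta$. Every $x\in G$ is of the form $Q_0(Xv,v)$ with $X$ traceless and $Q_0$-symmetric. Locally uniformly,
\begin{equation}\label{eq:shear}
\exp\big(X/2T^n\big)\in\SL_n(\R)\quad\text{acts by}\quad (s,v)\mapsto(s+x(v),v)+o(1).
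\end{equation}

For a prime $p$, to be chosen below, we set
\[
U:=(\Q_p/\Z_p)^{n-1},\qquad U_q:=(p^{-q}\Z_p/\Z_p)^{n-1},\qquad A:=G\times U .
\]
A \emph{direction} is a point $d=(\theta,z)$ of $\cD:=\Theta\times\mathbb P^{n-2}(\Q_p)$, where $z$ is represented by a primitive vector in $\Z_p^{n-1}$. Its stabiliser is
\[
A_d:=\{(x,u)\in A:\ x(\theta)=0,\ \langle z,u\rangle=0\}.
\]
Two directions are \emph{transverse} if $\theta\ne\theta'$ and $z\ne z'$. In that case $A_d+A_{d'}=A$. The group $B:=H\times\SL_{n-1}(\Z_p)$ acts on $A$ and on $\cD$.

A \emph{system} is an ergodic probability preserving action of $A$ on a standard space. Actions on measure algebras are always realised as actions on points \cite{Mac}.

\section{The limiting process}\label{sec:lim}

Most of the paper is devoted to the following statement.

\begin{thm}\label{th:lattice}
For a Haar random unimodular lattice $\Lambda$ in $\R^n$, $n\ge3$, the process $\Xi_T(\Lambda)$ converges to the Poisson process on $\R\times\cV$ with intensity $\zeta(n)^{-1}ds\,dv$.
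\end{thm}

Until Section \ref{sec:proof} we assume that it fails. Let $E$ be the space of quadruples $(s,v,t,y')$, where $s\in\R$, $v$ is a nonzero null vector, $t\in\Q_p/\Z_p$, and $y'\in\Z_p^{n-1}$ is primitive. We take $(v,t,y')$ up to a common sign. The group $A$ acts by $s\mapsto s+x(v)$ and $t\mapsto t+\langle y',u\rangle$. Each point of $E$ has a direction, and $A\rtimes B$ is transitive on $E$.

\begin{prop}\label{prop:limit}
For some prime $p$ there are a system $\Omega$, on which the action extends to $A\rtimes B$, and an equivariant point process $\xi$ on $E$ with the following properties.
\begin{enumerate}
\item[(i)] The intensity of $\xi$ is an invariant Radon measure, and the second factorial moment measure is at most its square.
\item[(ii)] A function of $(\omega,y)$, $y\in\xi(\omega)$, which is invariant under the stabiliser $A_d$ of $y$ depends only on $y$.
\item[(iii)] For some $\varphi\in C_c(\R\times\cV)$ with $0\le\varphi\le\frac12$, the function $f_0:=\varphi(s,v)1_{t=0}$ satisfies $\E\prod_\xi(1-f_0)\ne\exp(-\E\sum_\xi f_0)$.
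\end{enumerate}
\end{prop}

\begin{proof}
The averages $\E\prod(1-\varphi)$ determine the law of a point process. Hence, for some $\varphi$ and along some sequence of $T$, they converge to a value different from the Poisson one.

Take $g$ Haar random in $\SL_n(\R\times\Q_p)/\SL_n(\Z[1/p])$, and consider the points $\pm(y_\infty,y_p)$ of $g\SL_n(\Z[1/p])e_1$ in the coordinates $(s,v,y_p)$. Those with $y_p$ primitive in $\Z_p^n$ give $\Xi_T(\Lambda)$. Write $y_p=(t,y')$. Among these points, the proportion with $y'$ imprimitive is $O(p^{1-n})$. We choose $p$ so large that deleting them does not restore the Poisson value.

Pass to a weak limit. It is invariant under $H\times\SL_n(\Q_p)$ and, by \eqref{eq:shear}, under $G$. Keeping the points with $y'$ primitive and reducing $t$ modulo $\Z_p$, we obtain $\xi$ and (iii). Linearly independent pairs form one orbit of $\SL_n(\R\times\Q_p)$, so Rogers' formula \cite{Rog} shows that their mean measure is the square of the intensity. Dependent pairs differ by a power of $p$. Thus second moments are locally bounded, intensities converge, and (i) holds.

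Let $S\cong\SL_{n-1}\ltimes\mathbb G_a^{n-1}$ be the stabiliser of a vector. Before the limit, the Palm measure at a point is the image of the invariant measure on $S(\R\times\Q_p)/S(\Z[1/p])$. The group $S(\Q_p)$ has a spectral gap on this fixed space. On the base this follows from the bounds for Hecke operators \cite{COU}. On the orthogonal complement it follows from relative property (T) \cite{BHV}. The Palm measures at different points are translates of one another by elements of $H\times\SL_n(\Q_p)$ and by the matrices \eqref{eq:shear}. They therefore converge to the Palm measures of the limit. The gap is an inequality for variances of bounded continuous functions, so it passes to the limit.

When $y'\ne0$, the transvections $t\mapsto t+\langle y',u\rangle$, $u\in\Q_p^{n-1}$, which fix $y_p$ form an unbounded subgroup of a Levi factor of its stabiliser. Here we use $n\ge3$. By the Howe--Moore theorem \cite{HM} and Mautner's lemma, this subgroup is ergodic for the limiting Palm measure. This proves (ii).

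Finally, (i) and the ergodic theorem show that almost all $A$-ergodic components have the same intensity. With (ii), this shows that invariant functions on $\Omega$ are constant.
\end{proof}

\section{Flat functions}\label{sec:flat}

\subsection{Moments and conditional expectations}

A \emph{flat function} on a system $\cX$ is a measurable function $f(\omega,d)$ on $\cX\times\cD$, countably supported in $d$, with $f(a\omega,d)=f(\omega,d)$ for $a\in A_d$. We write
\begin{gather*}
S(f):=\sum_df(\cdot,d),\qquad \textstyle\int f:=\E S(f),\qquad \langle f,g\rangle:=\int fg,\\
I_1(f):=S(f)-\textstyle\int f,\qquad I_2(f):=\tfrac12\big(I_1(f)^2-S(f^2)\big).
\end{gather*}
A bounded flat function $f$ is \emph{regular} if:
\begin{enumerate}
\item[(a)] $S(|f|)\in L^2$, and the measure $P\mapsto\int|f|1_P$ on $\cD$ is absolutely continuous;
\item[(b)] for every $a\in A$, almost surely $f(\omega,d)f(a\omega,d')=0$ whenever $d,d'$ are distinct and not transverse;
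\item[(c)] the function $a\mapsto\langle a|f|,|f|\rangle$ has mean zero on $G$ and on $U$.
\end{enumerate}
A flat function dominated by a regular one is regular. By Proposition \ref{prop:limit}(i), the points of $\xi$ have distinct directions and $f_0$ defines a regular flat function on $\Omega$.

For $P\subset\cD$, let $\widehat A_P$ be the set of characters which are nontrivial on both $G$ and $U$, and trivial on $A_d$ for some $d\in P$. Such a character determines $d$.

\begin{lem}\label{lem:mom}
If $f$ is regular, the spectral measure of $I_1(f1_P)$ is carried by $\widehat A_P$. Sums of regular functions are regular. For $k\le4$ and regular $f_1,\dots,f_k$,
\begin{equation}\label{eq:prod}
\E\sum_{d_1,\dots,d_k\ \mathrm{distinct}}f_1(d_1)\cdots f_k(d_k)=\prod_i\textstyle\int f_i .
\end{equation}
\end{lem}

\begin{proof}
We may take all functions nonnegative. By (b) and the identity $A_d+A_{d'}=A$, the off-diagonal part of $\E[S(f1_P)S(af1_P)]$ does not depend on $a$. The diagonal part is $\langle f1_P,af1_P\rangle$, whose spectral measure is carried by $\widehat A_P$ because of (c). By ergodicity, this proves the first claim.

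Consequently, statistics over disjoint sets of directions are uncorrelated. This gives \eqref{eq:prod} for $k=2$, as an identity of measures on $\cD^2$. Property (b) for sums follows, and (a) and (c) are clear.

For $P$ in a countable algebra of subsets of $\Theta$ containing a basis, the Birkhoff averages of $S(f1_P)$ along $\R x_0$ converge almost surely to $\int f1_P$. On the direction $\theta$, the element $tx$ acts as $t\,x(\theta)x_0$. Cut $P$ into pieces on which $x(\theta)$ is nearly constant. We find that, almost surely, the averages along $\R x$ have the same limit \emph{for all} $x\in G$ without zeros on $\overline P$.

Now give $(\omega,d_1,\dots,d_{k-1})$ the weight $f_1(d_1)\cdots f_{k-1}(d_{k-1})$. By induction this is a finite measure. It is preserved by the flow along any $x$, depending measurably on $\theta_1,\dots,\theta_{k-1}$, which vanishes at these points. By Birkhoff's theorem, summation over those $d_k$ for which some such $x$ has $x(\theta_k)\ne0$ multiplies the total weight by $\int f_k$.

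For $k=3$ this covers all tuples, since a product of two linear forms separates one point from two others. The case $k=3$ shows that collinear triples $\theta_1,\theta_2,\theta_3$ almost surely do not occur. The same products then cover all tuples for $k=4$.
\end{proof}

Thus moments of order at most four agree with those of a Poisson process:
\begin{equation}\label{eq:wick}
\E I_1(f)I_1(g)=\langle f,g\rangle,\quad \E I_2(f)I_2(g)=\tfrac12\langle f,g\rangle^2,\quad \E I_1(f)^4=3\|f\|^4+\textstyle\int f^4 .
\end{equation}
Let $\cH(\cX)$ be the completion of the space of regular functions. Both $I_1$ and $I_2$ extend to it continuously, and its bounded integrable elements are regular. It is a separable lattice of functions, stable under truncation. Hence $\cH(\cX)=L^2(Y(\cX))$ for a standard $\sigma$-finite $A$-space $Y(\cX)$ over $\cD$. Proposition \ref{prop:limit}(ii) says that $E$ is an invariant subset of $Y(\Omega)$.

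For a factor $\cX\to\cX'$ with conditional measures $\mu_\omega$, put $f^\flat(\omega,d):=\int f(\cdot,d)\,d\mu_\omega$.

\begin{lem}\label{lem:cond}
If $f$ is regular, then so is $f^\flat$, and $\E[I_1(f)|\cX']=I_1(f^\flat)$.
\end{lem}

\begin{proof}
Let $f\ge0$. The random measure $\eta(P):=\E[S(f1_P)|\cX']$ has atoms $f^\flat$, and the centred variable $\eta(P)$ has spectrum in $\widehat A_P$. Therefore $\E\,\eta\otimes a\eta$ is a product measure off the diagonal, and $\Cov(\eta(\cD),a\eta(\cD))=\langle f^\flat,af^\flat\rangle$. So $f^\flat$ is regular. For the same reason $\Cov(\eta(\cD),S(f^\flat))=\|f^\flat\|^2$. Hence $\eta(\cD)-S(f^\flat)$ has variance zero.
\end{proof}

It follows that $\flat$ is the orthogonal projection onto $\cH(\cX')$. The inclusion of $\cH(\cX')$ in $\cH(\cX)$ is induced by a measure preserving map from an invariant subset of $Y(\cX)$ onto $Y(\cX')$.

\subsection{Saturation}

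We call $\cX'$ \emph{saturated} if $\E[I_2(h)|\cX']=0$ for every ergodic extension $\cX$ and every $h\in\cH(\cX)$ with $h^\flat=0$. This is a variant of Austin's notion of a sated system \cite{Aus}.

Suppose that $h,h'$ live on two extensions of $\cX'$. Let $O(h,h')$ be their inner product, regarded as a function of the ergodic component of the relatively independent joining. By \eqref{eq:wick},
\begin{equation}\label{eq:O}
\tfrac12\E\,O(h,h')^2=\big\langle\E[I_2(h)|\cX'],\ \E[I_2(h')|\cX']\big\rangle .
\end{equation}

\begin{prop}\label{prop:sat}
There is a saturated extension $\tO$ of $\Omega$ by a compact metrisable group $K$. The lifts of the elements of $B$ to $\tO$ form a locally compact group $\tB$, normalising $A$, with $\tB/K=B$.
\end{prop}

\begin{proof}
Write $q(h):=\E[I_2(h)|\Omega]$, where $h$ lives on any ergodic extension of $\Omega$. Let $h_c$ be the projection of $h$ to the maximal isometric subextension. Invariant functions on a relative product are measurable with respect to the isometric parts \cite{Fur,Zim}. Hence $O(h,h')=O(h_c,h')$ for all $h'$, and \eqref{eq:O} gives $q(h)=q(h_c)$. By separability, some ergodic compact group extension $\tO$, with group $K$, carries functions $h_i$ such that the $q(h_i)$ are dense among all the $q(h)$.

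Let $h$ live on an extension of $\tO$, with $h^\flat=0$, and put $\tilde q:=\E[I_2(h)|\tO]$. Over $\Omega$, the values of $O(h,h_i)$ are $\langle h,kh_i\rangle=0$, $k\in K$. Hence $\int_Kk\tilde q\,dk=q(h)=0$. The function $k\mapsto\langle k\tilde q,\tilde q\rangle$ is continuous, and it is nonnegative by \eqref{eq:O}. So $\tilde q=0$, and $\tO$ is saturated.

We may replace $\tO$ by its $K$-invariant factor generated by $\Omega$ and $I_1(\cH(\tO))$. Then $\tO$ is unique up to isomorphism over $\Omega$. Indeed, an ergodic joining of two such systems over $\Omega$ is a compact group extension of each. If $h$ lives on the joining and is orthogonal to one of them, then \eqref{eq:O} gives $\langle h,kh\rangle=0$ for all $k$ in that compact group. So $h=0$. The two systems thus have the same space $\cH$, and they coincide.

Applying uniqueness to the twists of $\tO$ by elements of $B$ gives the lifts. They form a Polish group, which is an extension of $B$ by $K$.
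\end{proof}

\subsection{Stability of the Laplace functional}

For regular $f$ with $0\le f\le\frac12$ and $\int f\le\int f_0$, we define
\[
\Psi(f):=e^{\int f}\,\E\prod_d(1-f)=\E\exp\big(-I_1(f)+S(f+\log(1-f))\big).
\]
The second expression shows that $\Psi$ is norm continuous on this class. We have $\Psi(0)=1$ and $\Psi(f_0)\ne1$.

\begin{lem}\label{lem:lap}
For such a function $f$ on an ergodic extension of $\tO$,
\[
|\Psi(f)-\Psi(f^\flat)|\ll\big(\|f\|^2-\|f^\flat\|^2\big)^{9/8}.
\]
\end{lem}

\begin{proof}
Put $g:=f^\flat$, $h:=(f-g)/(1-g)$ and $W:=\prod(1-g)$. Then $h^\flat=0$ and $\int h=\int f-\int g$. By Lemma \ref{lem:cond} and saturation,
\[
\Psi(f)-\Psi(g)=e^{\int g}\,\E\mathcal R,\qquad \mathcal R:=W\Big(e^{\int h}\prod(1-h)-1+I_1(h)-I_2(h)\Big).
\]
Let $\eps:=\|h\|^2\le4\|f-g\|^2$, which we may assume small, and let $\eta:=\eps^{1/8}$. Let $N$ count the directions with $|h|>\eta$. With $h':=h1_{|h|\le\eta}$, put $J:=S(h')-\int h$ and $F:=S(h'^2)$. Lemma \ref{lem:mom} gives
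\begin{gather*}
\E(J^2+F)\ll\eps,\qquad \E(J^4+F^2)\ll\eta^2\eps,\\
\E N(N-1)\le\eps^{3/2},\qquad \E N(J^2+F)\ll\eps^{7/4}.
\end{gather*}
The quantity $We^{\int h}\prod(1-h)$ is bounded, $1-h\in[\frac12,2]$, and
\[
e^{\int h}\prod(1-h')=\exp\big(-J-F/2+O(\eta F)\big).
\]
If $N=0$, Taylor's formula therefore gives $|\mathcal R|\ll|J|^3+|J|F+F^2+\eta F$. If $N=1$ and $y$ is the large value of $h$, then $1-I_1+I_2=(1-y)(1-J)+(J^2-F)/2$, so that $|\mathcal R|\ll J^2+F$. If $N\ge2$, then $|\mathcal R|\ll N^2+J^2+F$. Altogether $\E|\mathcal R|\ll\eta\eps$.
\end{proof}

\section{A gap for self-joinings}\label{sec:gap}

An ergodic self-joining of $\tO$ defines a contraction $\mathsf T$ of $\cH(\tO)$: lift along the second coordinate and project to the first. Let $\cS$ be the set of these operators. They preserve the class on which $\Psi$ is defined.

\begin{lem}
The set $\cS$ is a weakly compact semigroup, closed under adjoints.
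\end{lem}

\begin{proof}
Adjoints come from exchanging the coordinates. Given two joinings, form their relative product over the middle copy of $\tO$. By saturation and \eqref{eq:O}, we have $O(f,g)=\langle f^\flat,g^\flat\rangle$ almost surely. So almost every ergodic component realises the product of the two operators.

Suppose that ergodic joinings converge weakly and their operators converge to $\mathsf T$. Consider the inner product of $f$ and $g$, lifted along the two coordinates, as a function of the ergodic component of the limit. By \eqref{eq:wick}, it has mean $\langle f,\mathsf Tg\rangle$ and second moment $\langle f,\mathsf Tg\rangle^2$. So almost every component realises $\mathsf T$.
\end{proof}

We call $\|g\|^2-\|\mathsf Tg\|^2$ the \emph{loss} of $\mathsf T$ at $g$.

\begin{prop}\label{prop:gap}
There are an orthogonal projection $\Pi\in\cS$ and $\delta>0$ such that $f_1:=\Pi f_0$ is nonzero and no element of $\cS$ has loss in $(0,\delta)$ at $f_1$.
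\end{prop}

\begin{proof}
Fix $0<\kappa<|\Psi(f_0)-1|/\|f_0\|^2$. For projections in $\cS$, write $\Pi'\preceq\Pi$ if $\Pi'\le\Pi$ and
\[
|\Psi(\Pi'f_0)-\Psi(\Pi f_0)|\le\kappa\big(\|\Pi f_0\|^2-\|\Pi'f_0\|^2\big).
\]
This relation is transitive. Starting from the identity, choose $\Pi_{j+1}\preceq\Pi_j$ with $\|\Pi_{j+1}f_0\|$ within $2^{-j}$ of the infimum. The strong limit $\Pi$ satisfies $\Pi\preceq\Pi_j$ for all $j$. So $\Pi'\preceq\Pi$ implies $\Pi'f_0=f_1$, and the choice of $\kappa$ gives $f_1\ne0$.

Suppose that $\mathsf T$ has loss less than $\delta$ at $f_1$, and put $\mathsf P:=\Pi\mathsf T^*\mathsf T\Pi$. By the spectral theorem, the loss of $\mathsf P$ at each $\mathsf P^jf_1$ is less than $2\delta$. If $\delta$ is small, Lemma \ref{lem:lap} shows that each application of $\mathsf P$ changes $\Psi$ by at most $\kappa$ times the loss. Hence $\lim\mathsf P^j\preceq\Pi$. Thus $\mathsf Pf_1=f_1$, and the loss of $\mathsf T$ is zero.
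\end{proof}

Since $\tB$ normalises $\cS$, the same gap holds for the semigroup $\cS\tB$, at every point of
\[
\mathcal O:=\{\mathsf Tf_1:\ \mathsf T\in\cS\tB,\ \|\mathsf Tf_1\|=\|f_1\|\}.
\]
Fix $r<\|f_1\|/2$ with $4r\|f_1\|<\delta$. Let $\cU$ be the set of points of $\mathcal O$ joined to $f_1$ by a chain in $\mathcal O$ with steps at most $r$. Let $\Omega'$ be the factor of $\tO$ generated by $I_1(\cU)$.

The loss is $2\|f_1\|$-Lipschitz on $\mathcal O$. So if it vanishes at one point of $\cU$, it vanishes on all of $\cU$. Applying this to $\mathsf T$ and $\mathsf T^*$, we see that every $\mathsf T\in\cS\tB$ with $\mathsf Tf_1\in\cU$ permutes $\cU$. Zero loss at $g$ means that the joining identifies $I_1(g)$ with $I_1(\mathsf Tg)$. Hence $\mathsf T$ induces an automorphism of $\Omega'$, which normalises $A$ through an element of $B$. These pairs form a subgroup $L$ of $\operatorname{Aut}(\Omega')\times B$. Let $C$ be the kernel of $L\to B$. It contains $G$.

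\begin{lem}\label{lem:lc}
The set $\{c\in L:\|cf_1-f_1\|\le r\}$ is compact. Moreover, $f_1$ is the projection of $f_0$ to $\cH(\Omega')$.
\end{lem}

\begin{proof}
The image of $f_1^2$ on $\Theta$ is absolutely continuous. A divergent sequence in $H$ concentrates it, along a subsequence, near a proper subvariety. Elements of $\cS$ commute with multiplication by functions on $\cD$. So $\langle cf_1,f_1\rangle\to0$ when the image of $c$ in $B$ diverges.

The operators in question therefore form a weakly compact set. They have zero loss on $\cU$, so weak convergence among them implies strong convergence on $\cU$, and likewise for their inverses. This proves the first claim.

The projection $\Pi$ has zero loss on $\cU$, so it fixes $\cU$. Its joining is then diagonal on $\Omega'$. Hence $f_1\in\cH(\Omega')\subset\Pi\cH(\tO)$, which gives the second claim.
\end{proof}

Thus $L$ is locally compact. Choose an open almost connected subgroup $L_1$ containing the compact stabiliser of $f_1$. It contains $\{c:\|cf_1-f_1\|<r_1\}$ for some $r_1\le r$. By the Gleason--Yamabe theorem \cite{MZ}, $L_1$ has a compact normal subgroup $N_1$ with Lie quotient which moves $f_1$ by less than $r_1/4$.

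Put $N:=N_1\cap C$ and $\Omega'':=\Omega'/N$. Let $f_2$ be the projection of $f_0$ to $\cH(\Omega'')$. It is the $N$-average of $f_1$, so $f_2\ne0$ and
\begin{equation}\label{eq:near}
\mathsf T\in\cS,\quad\|\mathsf Tf_2-f_2\|<r_1/2\quad\Longrightarrow\quad\mathsf T\text{ lies in a fixed compact subset of }C\cap L_1 .
\end{equation}

\section{The symmetry group of the factor}\label{sec:lie}

\subsection{Coordinates}

The preimage $\tB_1$ of $L_1$ in $\tB$ is open, hence of finite index. Let $L^\circ$ be the identity component of $L_1/N$. It injects into $(L_1/N_1)\times H$, so it is a Lie group. Its Lie algebra is $\fc\rtimes\fh$, where $\fc$ is the Lie algebra of $(C\cap L_1)/N$. The identity component $B^\circ$ of the image of $\tB_1$ has Lie algebra $\mathfrak k\oplus\fh$, where $\mathfrak k\subset\fc$ belongs to a compact connected group $K^\circ$.

Let $N_2\subset N_1/N$ be the part coming from $\tB_1$. The normal subgroup $N_1/N$ embeds in $B$ and is profinite, so it commutes with $L^\circ$. The group $N_2$ acts trivially on $\cV$ and projects onto an open subgroup of $\SL_{n-1}(\Z_p)$.

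The $K$-invariant flat functions on $\tO$ come from $\Omega$. So $K$ is transitive on the fibres of $Y(\tO)$ over $E$, and this part of $Y(\tO)$ is a finite union of orbits of $A\rtimes\tB_1$. Let $Y_1\subset Y(\Omega'')$ be the union of the images of those orbits which lie in the domain of the map to $Y(\Omega'')$. It supports $f_2$.

The coordinates $(s,v)$ descend from each orbit to its image. Indeed, if $P\subset P'$ are the two stabilisers, then $P'/P$ has a finite invariant measure. The factor by which $P'$ rescales $v$ is a homomorphism to $\R_{>0}$ which is trivial on $P$, so it is trivial. The same argument then applies to the shift of $s$.

We fix such coordinates on each orbit in $Y_1$. Two choices differ by a constant rescaling of $v$ and an affine change of $s$. Hence
\begin{equation}\label{eq:f2}
f_2=\sum_{i=1}^k\kappa_i\,\varphi_i(s,v),\qquad \varphi_i\in C_c(\R\times\cV),
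\end{equation}
where $\kappa_i$ is the projection of the function $1_{t=0}$ on the $i$th orbit. Each $\kappa_i$ is invariant under $G\rtimes\tB_1$, takes finitely many values, and has sum at most one along every $U$-orbit.

\begin{lem}\label{lem:lie}
The group $L^\circ$ preserves every $GB^\circ$-orbit in $Y_1$. Moreover, $Y_1/UN_2$ has an $L^\circ$-equivariant quotient $\R\times M$, with first coordinate $s$, such that:
\begin{enumerate}
\item[(i)] $M$ is a finite union of $B^\circ$-orbits $M_i$, and $v$ is a proper map $M\to\cV$;
\item[(ii)] the actions of $\fc$ and $\fh$ on $M$ commute.
\end{enumerate}
\end{lem}

\begin{proof}
The space $Y_1/N_2$ is a countable union of $GB^\circ$-orbits of positive measure. Each is therefore open in its $L^\circ$-orbit, which carries an invariant Radon measure. Fix one of them, $\R\times M'$. The fibres of $M'\to\cV$ are finite unions of $K^\circ$-orbits. An element $X\in\fc$ preserves $\theta$ and commutes with $G$, so
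\[
Xv=\rho_Xv,\qquad Xs=2\rho_Xs+b_X,
\]
with smooth functions $\rho_X,b_X$ on $M'$ depending $B^\circ$-equivariantly on $X$.

Fix $v_0\in\cV$, with fibre $F$. Let $\fu\subset\fh$ be the nilradical of the stabiliser of its line, and let $a_t$ be the usual split one-parameter group with $a_tv_0=e^tv_0$. The action of $\fu$ on $F$ commutes with $K^\circ$, so it factors through a compact group. On $\fc$, however, $\fu$ acts nilpotently. Hence the map $X\mapsto\rho_X|_F$ kills $[\fu,\fc]$.

Put $\fc':=[\fh,\fc]$. This module has no trivial summand, so the $\fu$-fixed vectors in its dual have positive $a_t$-weights. Suppose that $\rho$ does not vanish on $\fc'$. Then there is $\alpha>0$ such that, at every point with $\|v\|\ge1$, some unit vector $X\in\fc'$ has $-\rho_X\gg\|v\|^\alpha$. Following these vector fields, we reach $\|v\|=1$ in bounded time. Consequently, a fixed compact subset of the $L^\circ$-orbit meets every line $\R\times\{m\}$ with $\|v(m)\|\ge1$. Its translates by $[0,1]x_0$ form a compact set of infinite measure, which is impossible.

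So $\rho=0$ on $\fc'$. For $\fh$-invariant $X$, the function $\rho_X$ is bounded. Hence all the fields in $\fc$ are complete on $\R\times M'$, which proves the first claim.

Let $\fn$ be the subalgebra generated by $\fc'$. It is an ideal, and it preserves $v$. As above, its restriction to $\R\times F$ kills $[\fu,\fn]$. This restriction is therefore a quotient of an algebra of negative $a_t$-weights, so it is nilpotent. The corresponding nilpotent group preserves the finite measure on $F$, and the shift of $s$ is a cocycle with values in $L^2(F)$.

By Guichardet's theorem \cite{Gui}, a cocycle of a nilpotent group in a unitary representation without invariant vectors is a limit of coboundaries. Apply this to the component orthogonal to the invariant functions. The cocycle is $K^\circ$-equivariant, so we may average the approximating coboundaries over $K^\circ$. They then come from locally constant functions and vanish. Thus $b_X$ is $\fn$-invariant for $X\in\fn$.

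For $X\in\fc$ and $X'\in\fn$, apply $[X',X]\in\fn$ to $v$ and to $s$. This shows that $X'\rho_X=0$ and that $X'b_X$ is $\fn$-invariant. A derivative along $X'$ is orthogonal to the invariant functions on $F$, so $X'b_X=0$.

Finally, $Y_1/UN_2$ consists of finitely many $GB^\circ$-orbits, on which these conclusions hold. In each of them, identify the points of $M'$ which are not separated by continuous $\fn$-invariant functions. The functions $v,\rho_X,b_X$ descend to the quotient $M$. Since $\fn\supset[\fh,\fc]$ acts trivially on $M$, we obtain (ii).
\end{proof}

Let $\Gamma$ be the connected Lie group of transformations of $\R\times M$ generated by $\fc$. The identity component of the kernel of its action on $M$ consists of shears
\[
\tau_x:(s,m)\mapsto(s+x(m),m),\qquad x\in V_1,
\]
where $V_1\supset G$ is a finite-dimensional space of analytic functions on $M$.

\subsection{First-order maps}

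A linear map $\beta$ between subspaces of $V_1$ is of \emph{first order} if $(\beta x)(m)=0$ whenever $x$ and its differential vanish at $m$. Starting from $V^{(0)}:=G$, let $V^{(j+1)}$ be the span of the images of all first-order maps $V^{(j)}\to V_1$. This increasing sequence stabilises at a $B^\circ$-invariant space $V$.

Define $w_m\in V^*$ by $w_m(x):=x(m)/\|v(m)\|^2$. Fix a component $M_i$. Let $Z:=\{w_m:m\in M_i\}$, let $\widehat Z$ be the cone over $Z$, and let $W$ be its span. The cone is an orbit of $\R_{>0}\times B^\circ$, which acts through the identity component of an algebraic group. It is thus a connected embedded analytic manifold. Its tangent space at $w_m$ is the annihilator of the functions vanishing to second order at $m$. Put $D:=\dim W\ge5$ and $e:=\dim Z\ge1$.

\begin{lem}\label{lem:alg}
\begin{enumerate}
\item[(i)] No nonzero $\lambda\in V^*$ is tangent to $\widehat Z$ on a nonempty open set.
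\item[(ii)] Let $\mathsf Q:V\times V\to V$ be symmetric and bilinear. Suppose that every $\mathsf Q(x,\cdot)$ is of first order, and that $\mathsf Q(x,x)$ vanishes wherever $x$ does. Then $\mathsf Q=0$.
\item[(iii)] The Lie algebra of linear vector fields on $W$ tangent to $\widehat Z$ has dimension less than $De$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Such a $\lambda$ kills the squares of an open set of linear forms on $\R^n$, so it kills $G$. We show by induction that no nonzero functional on $V^{(j)}$ has the property in question. Let $\lambda$ have it on $V^{(j+1)}$, so that $\lambda=0$ on $V^{(j)}$, and let $\beta:V^{(j)}\to V_1$ be of first order. On a smaller open set, $\beta$ and $x\mapsto\lambda(x)\cdot1$ are given by smooth differential operators $\partial_1,\partial_2$ of order at most one. For $x\in V^{(j)}$ we get $\lambda(\beta x)=[\partial_2,\partial_1]x$. The commutator has order at most one, so $\lambda\circ\beta=0$ by induction.

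(ii) A generic choice of $D-1$ points of $Z$ spans a hyperplane of $W$ which is transverse to $\widehat Z$ at these points. Such hyperplanes fill an open set. For $x$ defining one of them, $\mathsf Q(x,x)$ is proportional to $x$ on $M_i$. This polynomial condition then holds for all $x$, so $\mathsf Q(x,x)=\lambda(x)x$ on $M_i$ for a linear form $\lambda$. Polarising and using the first-order condition, we see that $\lambda$ is everywhere tangent to $\widehat Z$. So $\lambda=0$, on every component.

(iii) If $e=1$, the algebra modulo scalars is a finite-dimensional algebra of analytic vector fields on a curve. So the algebra has dimension at most $4<D$.

Let $e\ge2$. By (i), $c:=D-e-1\ge1$. Choose generic $w_1,\dots,w_{D-1}\in Z$, spanning a hyperplane $W'$. Requiring these vectors to be eigenvectors imposes at most $(D-1)e$ conditions. It suffices to show that a field $X$ satisfying them is scalar.

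The field $X$ preserves $T_{w_1}\widehat Z$, and hence the subspace $(T_{w_1}\widehat Z\cap W')/\R w_1$ of $W'/\R w_1$. This subspace has dimension $D-2-c$. By genericity, it meets the span of any $k$ of $w_2,\dots,w_{D-1}$ in dimension $(k-c)_+$. It is also the sum of its intersections with the eigenspaces of $X$. This is possible only if $w_2,\dots,w_{D-1}$ have the same eigenvalue. By symmetry, $X$ is scalar on $W'$. After subtracting that scalar, its image is spanned by one vector which is everywhere tangent to $\widehat Z$. Now apply (i).
\end{proof}

\subsection{The process of plates}

A point $y\in Y_1$ determines a \emph{plate} $(\ell,m,z,\sigma)$, where
\[
\ell(x):=s/\|v\|^2+w_m(x)\quad(x\in V),\qquad \sigma(u):=(\kappa_i(uy))_{i\le k}\quad(u\in U).
\]
We call $m$ the \emph{mark} of the plate, and the linear part of $\ell$ its \emph{normal}. The function $\sigma$ takes values in a finite set and depends only on $\langle z,u\rangle$. Its support in $\Q_p/\Z_p$ is nonempty and has bounded diameter.

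In this way $\Omega''$ carries a locally finite process $\eta$ of plates, with pairwise distinct $\theta$. Its law is invariant under $U$ and under $\Gamma$, which acts on $(s,m)$ and fixes $(z,\sigma)$. In particular it is stationary and ergodic under $V\times U$. By invariance under $B^\circ N_2$, the intensity of $m$ is smooth. Given $m\in M_i$, the law of $z$ is absolutely continuous and depends only on $i$.

Fix a small compact neighbourhood $\mathcal G$ of the identity in $\Gamma$, such that the elements of $\mathcal G^{-1}\mathcal G$ acting trivially on $M$ lie in $\tau_{V_1}$.

\begin{prop}\label{prop:rigid}
There are $\delta>0$ and a statistic $\Phi(\eta)=\sum_\eta g$, with $g$ continuous, compactly supported and vector-valued, such that the following holds. Every $V\times U$-ergodic self-joining of $\eta$ with $\E|\Phi(\eta)-\Phi(\eta')|^2<\delta$ is the graph of some $\gamma\in\mathcal G$ commuting with $V$. Moreover, $\gamma$ tends to the identity as this expectation tends to zero.
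\end{prop}

\begin{proof}
Consider $A$-ergodic self-joinings for which the expectation tends to zero for each member of a countable dense family of test functions. We include $f_2$ in the family, as \eqref{eq:f2} allows. Lift them to ergodic self-joinings of $\tO$. By \eqref{eq:near}, they are eventually given by elements $c_j$ of a compact subset of the Lie group $(C\cap L_1)/N$. Every limit point $c$ fixes $\eta$, and $c^{-1}c_j\to1$ along the subsequence. So the joinings are graphs of elements of $\Gamma$ tending to the identity.

Hence finitely many test functions suffice for $A$-ergodic joinings. Adding finitely many more, we may assume that only the identity in $\mathcal G$ fixes $g$. This gives the last claim.

A $V\times U$-ergodic joining as in the statement has such graphs among its $A$-components. By ergodicity, $\eta'=\gamma\eta$ almost surely for a unique random $\gamma\in\Gamma$. Translation by $x\in V$ conjugates $\gamma$, which multiplies it by a shear depending linearly on $x$. By Poincar\'e recurrence this shear vanishes. So $\gamma$ commutes with $V$, and it is constant.
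\end{proof}

\section{Comparing configurations on large boxes}\label{sec:box}

Let $\mathsf B_R$ be the ball of radius $R$ in $V$. Given scales $R,q$, we attach to $(x,u)\in V\times U_q$ its \emph{position} $b=(x/R,\,p^qu)$, lifted to $V\times\Z_p^{n-1}$.

A sequence of configurations $\eta_j$, with scales $R_j,q_j\to\infty$, is \emph{equidistributed} if the following holds for every $r>0$. When $(x,u)$ is uniform in $\mathsf B_{rR_j}\times U_{q_j}$, the configuration seen from $(x,u)$ converges in law to $\eta$, independently of the position, and the second moments of its linear statistics converge.

For two such sequences with the same scales, we pass to a subsequence along which the position and both configurations converge jointly. Conditioning on the position gives self-joinings $J_b$ of $\eta$. We first show that their ergodic components are governed by data attached to whole plates.

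In the limit, a plate with mark $m$ occupies a coset $\Sigma$ of $\ker w_m\times z^\perp$ in the space of positions. A \emph{label} on it is either empty or describes a second plate with the same direction and normal. The description consists of:
\begin{itemize}
\item a mark $m'$;
\item an affine function $\Delta$ of the real coordinate on $\Sigma$, giving $\ell'-\ell$;
\item a locally constant function on $\Sigma$ giving $\sigma'$ relative to $\sigma$, such that the set where $\sigma'=\sigma$ is empty or a coset of an open subgroup.
\end{itemize}

\begin{lem}\label{lem:label}
Along a subsequence there is a measure $\nu$ on labelled plates with the following property. For almost every $b$ and almost every ergodic component of $J_b$, the intensity of the plates of $\eta$, together with the plates of $\eta'$ having the same direction, is given by $\nu$ conditioned on $b\in\Sigma$.

Suppose that the normals of the plates of both configurations with marks in any compact subset of $M_i$ eventually lie in $Z$. Then for $m,m'\in M_i$ the linear part of $\Delta$ is the restriction of an element of $T_{w_m}Z$.
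\end{lem}

\begin{proof}
We omit the index $j$. Call two plates \emph{$k$-close} if their marks lie in the $k$th set of a compact exhaustion of $M$,
\[
|w-w'|\le k/R,\qquad|\ell(0)-\ell'(0)|\le k,\qquad z\equiv z'\bmod p^{q-k},
\]
and the supports of $\sigma,\sigma'$ in $U_q$ agree modulo $U_k$.

\emph{Step 1: local coincidences come from close pairs.} Fix a compact window in the space of plates. Consider the mean number, over the box, of pairs of plates from the two configurations which lie in the window, have $|\theta-\theta'|\le\eps$, and are not $k$-close. For large $k$, such a pair has $R|w-w'|$ large or $p^q|z-z'|_p$ large.

Given $N$, translate along the first plate, in the real or the $p$-adic direction respectively. This produces $N$ boundedly overlapping copies of the set where the pair is counted, inside a box of twice the radius. On them the first plate stays in the window, and the second lies in a window of measure $O(N)$. Partition $\Theta$ into cells of diameter $\eps$, and apply Cauchy--Schwarz and \eqref{eq:prod} in each cell. As $j\to\infty$ and then $\eps\to0$, the mean number of pairs in these larger windows is $O(N^{1/2})$. So the original mean is $O(N^{-1/2})$, which tends to zero as $k\to\infty$.

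\emph{Step 2: the labels.} For fixed $k$, a vanishing proportion of plates have two $k$-close partners, since the plates of $\eta'$ have distinct $\theta$. Let $k\to\infty$ slowly, and label each plate by its partner when there is exactly one. The difference $\ell'-\ell$ is affine in $x/R$, with linear part $R(w'-w)$. This gives the tangency statement. The offset of $\sigma'$ from $\sigma$ is an affine map on $\Sigma$ with finite image, which gives the coset property.

Let $\nu$ be a limit of the counting measures of labelled plates, divided by $Rp^q$. Labels which escape to infinity count as empty. By Step 1, the remaining labels account for all common directions in the limit.

\emph{Step 3: concentration.} Let $\psi$ be a continuous compactly supported function of a labelled plate. Let $F_N(x,u)$ be the sum of $\psi$ over the plates passing within real distance $N$ and $p$-adic distance $p^N$ of $(x,u)$, divided by the size of this window. As $j\to\infty$ and then $N\to\infty$, it converges weakly to the integral $F(b)$ of $\psi$ with respect to $\nu$ conditioned on $b\in\Sigma$.

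Expand the mean of $F_N^2$ against a continuous cutoff in $b$. Consider first the pairs with $|\theta-\theta'|>\eps$ and $|z-z'|_p>\eps$. Each contributes $(Rp^q)^{-2}$ times the integral of the cutoff over $\Sigma\cap\Sigma'$, with the Jacobian of this transverse intersection, up to a negligible error. This is a continuous kernel, so these pairs give the corresponding part of the mean of $F^2$. By \eqref{eq:prod}, the other pairs contribute $o(1)$ as $N\to\infty$ and $\eps\to0$.

Hence $F_N-F(b)\to0$ in $L^2$. By the ergodic theorem, the limit of $F_N$ is the intensity in the ergodic component.
\end{proof}

Let $\Lambda_i\subset\Z_p^{n-1}$ be the subgroup generated by the $z^\perp$, for $z$ in the support of its law on $M_i$. It is open. A \emph{correction} is a finite product of maps $\exp\beta(u)$, $u\in\Z_p^{n-1}$, where $\beta(u):V\to V$ is of first order and $(\beta(u)x)|_{M_i}$ depends only on $u\bmod\Lambda_i$. Its \emph{size} is the sum of the norms of the $\beta$.

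A correction is constant along each plate, as far as that plate is concerned. It therefore acts on plates: compose $\ell$ with it and rescale so that $w(x_0)=1$. Plates for which this is impossible are discarded. On a given compact set of marks, small corrections keep the normals in $Z$. Corrections of size tending to zero preserve equidistribution.

From now on, all configurations are realisations of $\eta$ with such corrections applied. We write $\rho_R(\eta,\eta')$ for the root mean square of $\Phi(\eta)-\Phi(\eta')$ over $\mathsf B_R\times U_q$.

\begin{prop}\label{prop:ext}
There are $\eps>0$ and a compact set $\mathcal C$ of maps $\Z_p^{n-1}/\bigcap_i\Lambda_i\to\Gamma$ with the following property. Let $\eta_j,\eta_j'$ be equidistributed, with $\rho_{R_j}(\eta_j,\eta_j')\le\eps$. After passing to a subsequence and applying to $\eta'_j$ a correction of size $O(1/R_j)$, there is $\gamma\in\mathcal C$ such that $J_{(X,u)}$ is the graph of $\gamma(u)$ for almost all $(X,u)\in V\times\Z_p^{n-1}$. The implied constant does not depend on the sequences.
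\end{prop}

\begin{proof}
\emph{Step 1: extension to a larger ball.} By \eqref{eq:wick} and Lemma \ref{lem:label}, the quantity $\E|\Phi(\eta)-\Phi(\eta')|^2$ has the same value $\mathcal E(b)$ on almost all components of $J_b$. Call $b\in\mathsf B_1\times\Z_p^{n-1}$ \emph{good} if $\mathcal E(b)\le\eps$. The other points have relative measure at most $\eps$. At good points, Proposition \ref{prop:rigid} gives a graph close to the identity.

Fix a small $\alpha>0$. Suppose that $\Sigma$ meets $\mathsf B_{1-\alpha}\times\Z_p^{n-1}$, and that three quarters of its part over $\mathsf B_1$ is good. For $\nu$-almost every such plate, $m'$ is close to $m$. The affine function $\Delta$ is small on the part of $\Sigma$ over $\mathsf B_2$. Also $\sigma'=\sigma$ on all of $\Sigma$, because a proper coset has measure at most one half. These errors tend to zero with $\eps$, uniformly for marks in a compact set.

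We claim that, for every $b$ over $\mathsf B_{1+\alpha}$, all but a small proportion of the plates through $b$ are of this kind. Those which miss $\mathsf B_{1-\alpha}$ have normals within angle $O(\sqrt\alpha)$ of a fixed line, so they are few. Next, average Haar measure on $\ker w_m\times z^\perp$ over $(m,z)$. The result is absolutely continuous. For the real factor, this holds because $\{(m,x):x(m)=0\}\to V$ is generically a submersion. For the $p$-adic factor, it follows from the absolute continuity of the law of $z$. So a set of small measure occupies a small part of most plates through $b$, uniformly in $b$. This proves the claim.

Choosing $\alpha$ and then $\eps$ small, we get $\mathcal E(b)<\delta$ for almost every $b$ over $\mathsf B_{1+\alpha}$. There $J_b$ is the graph of some $\gamma(b)\in\mathcal G$, which is determined by $\nu$.

\emph{Step 2: the form of $\gamma(b)$.} The mark $m'=\gamma(b)m$ is part of the label. So $X\mapsto\gamma(X,u)m$ is constant along $\ker w_m$, for almost every $m$ and then, by continuity, for all $m$. By Lemma \ref{lem:lie}(ii), it is also constant along $\ker w_{hm}$ for $h\in\exp\fh$. These hyperplanes span $V$. Hence the action on $M$ does not depend on $X$, and
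\[
\gamma(X,u)=\gamma_0(u)\,\tau_{y(X,u)}
\]
with $y$ bounded and $V_1$-valued.

On a plate with mark $m$, the function $y(X,u)(m)/\|v(m)\|^2$ differs from $\Delta(X)$ by a constant. This gives two identities in the sense of distributions, again for all $m$. The second derivatives of $y(X,u)(m)$ along $\ker w_m$ vanish. By the tangency in Lemma \ref{lem:label}, its derivative along $x\in V$ vanishes whenever $x$ vanishes to second order at $m$.

Mollify in $X$. The derivative of $y$ is a first-order map $V\to V_1$, so it takes values in $V$. The second derivative vanishes by Lemma \ref{lem:alg}(ii). Hence
\[
\gamma(X,u)=\gamma(u)\,\tau_{\beta(u)X},
\]
with $\gamma(u)\in\mathcal G$, and with $\beta(u)$ bounded and of first order. Since $m'$ and $\Delta$ do not depend on the $p$-adic coordinate, the actions of $\gamma(u)$ and $\beta(u)$ over $M_i$ are $\Lambda_i$-periodic. After correcting $\eta_j'$ by $\exp(-\beta(u)/R_j)$, the joining $J_{(X,u)}$ is the graph of $\gamma(u)$ over $\mathsf B_{1+\alpha}$.

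\emph{Step 3: iteration.} Let $\eps_0$ be a threshold for which Steps 1 and 2 hold. As $\eps\to0$, the maps $\gamma(u)$ tend to the identity. So for small $\eps$, the corrected pair satisfies the hypothesis with threshold $\eps_0$ at the scale $(1+\alpha)R_j$. Apply Steps 1 and 2 there. The new $\beta$ is zero and $\gamma(u)$ is unchanged, as we see on the smaller ball. Repeating this exhausts $V$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
We derive a contradiction from the existence of $\eta$. Apply the mean ergodic theorem for $U$ and then the pointwise ergodic theorem for $V$. This gives $q_j$, $R_j$, and sets $\mathcal T_j$ of configurations of probability at least $\frac12$, such that every sequence $\eta_j\in\mathcal T_j$ is equidistributed with scales $R_j'\ge R_j$ and $q_j$.

Use the notation $Z,W,D,e$ for the component $M_1$, and fix a closed coordinate ball $M^*\subset M_1$. Call a plate \emph{$R$-admissible} if its mark is in $M^*$, $|\ell(0)|\le R$, and $\sigma$ is not identically zero on $U_{q_j}$. We represent it by the point $(\ell(0)/R,w)\in\R\times Z$. By Egorov's theorem, we may assume that the counting measures of these points, divided by $R$, converge uniformly on $\mathcal T_j$ as $R\to\infty$. The limit has a bounded density.

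Choose $\gamma_1,\dots,\gamma_N\in\mathcal C$, $N\ge2$, such that every $\Phi\circ\gamma$ with $\gamma\in\mathcal C$ is within $\eps/4$ in $L^2$ of some $\Phi\circ\gamma_i$. Proposition \ref{prop:ext} and compactness provide one $j$ with the following property. Let $\eta_0,\eta_1$ be elements of $\mathcal T_j$ with corrections of size at most $1/j$, and suppose that $\rho_R(\eta_0,\eta_1)\le\eps$ for some $R\ge R_j$. Then:
\begin{enumerate}
\item[(a)] after a further correction of $\eta_1$ of size $O(1/R)$, we have $\rho_{N^2R}(\gamma_i\eta_0,\eta_1)\le\eps/2$ for some $i$;
\item[(b)] at least $R$ of the $R$-admissible plates of $\eta_1$ lie, after correction, within $O(1/R)$ of plates of $\eta_0$ belonging to a set of $O(R)$ plates that does not depend on $\eta_1$.
\end{enumerate}
For (b), note that there are $\asymp Rp^{q_j}$ admissible plates, and that in the limit they all carry bounded labels. From now on $j$ is fixed, and implied constants may depend on it.

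Take $R_0$ large. By separability, some $\mathcal A_0\subset\mathcal T_j$ of positive probability has $\rho_{R_0}$-diameter at most $\eps$. Fix $\eta_0\in\mathcal A_0$, apply (a) to all members of $\mathcal A_0$, and keep those with the most likely index $i$. Iterating, we obtain sets $\mathcal A_k$ of outer probability
\begin{equation}\label{eq:lower}
\gg N^{-k}\asymp R^{-1/2},\qquad R:=N^{2k}R_0,
\end{equation}
whose corrected members have $\rho_R$-diameter at most $\eps$. The sizes of the corrections add up to $O(1/R_0)<1/j$, so the iteration never stops.

We now bound this probability from above. Fix a corrected member $\eta_0$ of $\mathcal A_k$. A correction takes boundedly many values. On $W$, these lie in a compact subset of a Lie group of dimension at most $De-1$, by Lemma \ref{lem:alg}(iii).

Let $\mathcal F\subset(\R\times Z)^D$ be the set of admissible tuples which some element of this compact set carries to within $O(1/R)$ of a tuple of the plates of $\eta_0$ in (b). It is covered by $O(R^{D+De-1})$ balls of radius $O(1/R)$. The ambient dimension is $D(e+1)$, so $\mathcal F$ has volume $O(1/R)$.

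By (b), every member of $\mathcal A_k$ has $\gg R^D$ tuples of uncorrected plates in $\mathcal F$. All but $o(R^D)$ of them have linearly independent normals, because $Z$ is connected, analytic, and spans $W$. For tuples with independent normals, the proof of \eqref{eq:prod} applies verbatim with $V$ in place of $G$. So the expected number of such tuples of $\eta$ in $\mathcal F$ is $O(R^{D-1})$.

By Markov's inequality, $\mathcal A_k$ has outer probability $O(1/R)$. For large $k$ this contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:min} and \ref{th:poisson}]
We may fix the signature and write $Q=\lambda\,Q_0\circ g$, where $(\lambda,g)$ has an absolutely continuous law on $\R_{>0}\times\SL_n(\R)$. Condition on $\lambda$. By approximation in total variation, we may assume that $g$ has a continuous compactly supported density.

Consider a limit law of $(g,\Xi_T(g\Z^n))$. By \eqref{eq:shear}, it is invariant under $G$ acting on the second coordinate alone. On any event of positive probability defined by $g$, the law of the second coordinate is absolutely continuous with respect to the Poisson law, by Theorem \ref{th:lattice}. The Poisson law is $G$-ergodic. Hence the second coordinate is Poisson and independent of $g$.

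The variable $\mathcal N_T(Q,I)$ counts the points of $\Xi_T(g\Z^n)$ in the set
\[
\{(s,v):\ \lambda c_Qs\in I,\ \|g^{-1}v\|\le1\}.
\]
This set has null boundary, and its limiting intensity is $|I|$ by the definition of $c_Q$. By Siegel's mean value formula, the points with $\|v\|\le\eps$ contribute $O(\eps^{n-2})$ in expectation, uniformly in $T$. Disjoint intervals give disjoint sets. This proves Theorem \ref{th:poisson}, and with it Theorem \ref{th:min}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} J. S. Athreya and G. A. Margulis, \emph{Values of random polynomials at integer points}, J. Mod. Dyn. 12 (2018), 9--16.
\bibitem{Aus} T. Austin, \emph{Pleasant extensions retaining algebraic structure, I}, J. Anal. Math. 125 (2015), 1--36.
\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
\bibitem{BG} M. Bj\"orklund and A. Gorodnik, \emph{Poisson approximation and Weibull asymptotics in the geometry of numbers}, Trans. Amer. Math. Soc. 376 (2023), 2155--2180.
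\bibitem{Bou} J. Bourgain, \emph{A quantitative Oppenheim theorem for generic diagonal quadratic forms}, Israel J. Math. 215 (2016), 503--512.
\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001), 327--351.
\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.
\bibitem{Fur} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Anal. Math. 31 (1977), 204--256.
\bibitem{GGN} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Optimal density for values of generic polynomial maps}, Amer. J. Math. 142 (2020), 1945--1979.
\bibitem{GK} A. Ghosh and D. Kelmer, \emph{A quantitative Oppenheim theorem for generic ternary quadratic forms}, J. Mod. Dyn. 12 (2018), 1--8.
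\bibitem{Gui} A. Guichardet, \emph{Sur la cohomologie des groupes topologiques II}, Bull. Sci. Math. 96 (1972), 305--332.
\bibitem{HM} R. Howe and C. C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.
\bibitem{Kal1} O. Kallenberg, \emph{On the structure of stationary flat processes}, Z. Wahrsch. Verw. Gebiete 37 (1976), 157--174.
\bibitem{Kal2} O. Kallenberg, \emph{A counterexample to R. Davidson's conjecture on line processes}, Math. Proc. Cambridge Philos. Soc. 82 (1977), 301--307.
\bibitem{KY} D. Kelmer and S. Yu, \emph{Values of random polynomials in shrinking targets}, Trans. Amer. Math. Soc. 373 (2020), 8677--8695.
\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori}, arXiv:2601.03209.
\bibitem{Mac} G. W. Mackey, \emph{Point realizations of transformation groups}, Illinois J. Math. 6 (1962), 327--335.
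\bibitem{Mar} G. A. Margulis, \emph{Discrete subgroups and ergodic theory}, in: Number theory, trace formulas and discrete groups, Academic Press, 1989, 377--398.
\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{Rat} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983), 277--313.
\bibitem{Rog} C. A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.
\bibitem{Sod} A. S\"odergren, \emph{On the Poisson distribution of lengths of lattice vectors in a random lattice}, Math. Z. 269 (2011), 945--954.
\bibitem{Van} J. M. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. 210 (2000), 203--223.
\bibitem{Zim} R. J. Zimmer, \emph{Ergodic actions with generalized discrete spectrum}, Illinois J. Math. 20 (1976), 555--588.
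\end{thebibliography}

\end{document}
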